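\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem*{mainthm}{The Main Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gs}{\sigma}
\newcommand{\gD}{\Delta}
\newcommand{\sq}{\operatorname{Sq^1}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cat}{{\mathrm{CAT}}}
\newenvironment{enumeratea}{\begin{enumerate}[\upshape (a)]}{\end{enumerate}}

\begin{document}

\title{Manifolds with curvature bounded above can be triangulated}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1983 Berestovskii showed that every finite simplicial complex carries a metric with curvature bounded above. In 2013 Manolescu proved that in each dimension $n\ge 5$ some closed manifolds are not simplicial complexes, and Davis, Fowler and Lafont used hyperbolization to find aspherical examples for $n\ge 6$. In this paper we prove that no such example can be nonpositively curved. In fact, a closed topological manifold carries a metric with curvature bounded above if and only if it can be triangulated. A weak local convexity of the metric already forces a triangulation. It follows that the Davis-Fowler-Lafont manifolds are not homotopy equivalent to closed locally $\cat(0)$ manifolds, that $\cat(0)$ hyperbolization cannot be extended to any nontriangulable manifold of dimension $\ge 5$, and that the question of Davis, Fowler and Lafont about dimension $5$ has a negative answer among locally $\cat(0)$ manifolds.
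\smallskip

\noindent
\textbf{AMS classification numbers}. Primary: 57Q15, 53C23, Secondary: 20F65, 52A20
\end{abstract}

\section{Introduction}

A closed topological manifold $M^n$, $n\ge 5$, has a PL structure exactly when its Kirby-Siebenmann class $\gD\in H^4(M;\zz/2)$ is zero \cite{ks}. Let $\mu:\theta_3^H\to\zz/2$ be the Rokhlin homomorphism on the homology cobordism group, and let $\beta$ be the associated Bockstein. By Galewski-Stern \cite{gs} and Matumoto \cite{mat}, $M$ can be \emph{triangulated}, that is, it is homeomorphic to a simplicial complex, exactly when $\beta(\gD)\in H^5(M;\Ker\mu)$ is zero. Manolescu's theorem \cite{man} implies that this fails whenever $\sq(\gD)\neq 0$. Manifolds with $\sq(\gD)\ne0$ exist for all $n\ge 5$ \cite{gs5}.

Gromov's hyperbolization \cite{gromov} transfers such phenomena to aspherical manifolds. With it Davis and Januszkiewicz \cite{dj} built closed locally $\cat(0)$ manifolds of each dimension $\ge 5$ having no PL structure. These are still polyhedra. Davis, Fowler and Lafont \cite{dfl} then built closed aspherical manifolds $N^n$ with $\sq(\gD)\ne 0$ for each $n\ge 6$, and asked about $n=5$. They join two hyperbolized pieces by a homeomorphism which takes no account of the metrics, so nonpositive curvature is lost. One would like to know if this loss is necessary and, more generally, which manifolds carry a metric with an upper curvature bound in the sense of Alexandrov.

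Berestovskii \cite{ber} proved that every finite simplicial complex has a $\cat(1)$ metric (see also \cite[Ch.~II.5]{bh}). In the other direction, the local topology of homology manifolds with an upper curvature bound was determined by Lytchak and Nagano \cite{ln1,ln2}, following work of P.~Thurston \cite{th} in low dimensions; Fujioka and Gu \cite{fg} treat Busemann spaces. These local results do not decide our question, since any manifold can be triangulated locally. Nor is there a triangulation theorem for general spaces with an upper curvature bound: Kleiner \cite{kl} observed that it fails for locally compact, geodesically complete spaces of dimension $2$.

We prove the converse of Berestovskii's theorem for manifolds. Call a metric space $(X,d)$ \emph{weakly convex} if each point has a neighborhood $U$, a constant $\Lambda\ge1$ and a continuous map $\gamma:U\times U\times[0,1]\to X$ such that $\gamma(x,y,\cdot)$ is a shortest geodesic of constant speed from $x$ to $y$ and, for all $p,x,y,y'\in U$,
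\begin{align}
d(p,\gamma(x,y,t))&\le (1-t)\,d(p,x)+t\,d(p,y),\label{e:convex}\\
d(\gamma(x,y,t),\gamma(x,y',t))&\le \Lambda t\, d(y,y').\label{e:cone}
\end{align}
Spaces with curvature bounded above are weakly convex, by comparison with small triangles in the model plane. So are spaces which are locally convex in the sense of Busemann, or which locally have a conical geodesic bicombing in the sense of \cite{dl}. A metric on a manifold is always assumed to induce its topology.

\begin{mainthm}
For a closed topological manifold $M$ the following are equivalent.
\begin{enumeratea}
\item $M$ can be triangulated.
\item $M$ has a metric with curvature bounded above.
\item $M$ has a weakly convex metric.
\end{enumeratea}
\end{mainthm}

Thus, for $n\ge5$, the class $\beta(\gD)$ is the complete obstruction to an upper curvature bound. This has the following consequences for hyperbolization.

\begin{cor}
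\begin{enumeratea}
\item For $n\ge 6$, the aspherical manifold $N^n$ of \cite{dfl} is not homotopy equivalent to any closed manifold with a locally $\cat(0)$ metric, or with a weakly convex one.
\item Let $f:M'\to M$ be a map of closed $n$-manifolds, $n\ge5$, which is injective on cohomology with all coefficients and satisfies $f^*\gD(M)=\gD(M')$, as a hyperbolization does. If $M'$ is locally $\cat(0)$, then $M$ can be triangulated.
\item Every closed locally $\cat(0)$ $5$-manifold can be triangulated. The Galewski-Stern $5$-manifold is not cobordant to a locally $\cat(0)$ manifold.
\end{enumeratea}
\end{cor}

The plan is to cut $M$ into small contractible cells, whose face poset is then a triangulated manifold homeomorphic to $M$. We embed $M$ in Euclidean space by distance functions and cut along smooth hypersurfaces. Our regular maps play the part of the strainer maps of \cite{ln1,ln2}, and Lemmas \ref{l:net}, \ref{l:regular}(c) and \ref{l:lift} are modeled on results in those papers. Unlike strainer maps, regular maps can be put in general position. This rests on a theorem about segments in the boundary of a convex body, which goes back to Ewald, Larman and Rogers \cite{elr}, and which was applied to differences of convex functions on Euclidean space in \cite{pr,fpr}. A generic linear function on $M$ then has only countably many critical points. We know nothing about their local structure, so we enclose them in contractible balls. This creates new critical points on the boundary spheres, but these turn out to be of a kind that can be removed by changing the function.

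\section{The construction}

Let $M$ be a closed connected $n$-manifold with a weakly convex metric. Manifolds of dimension $\le3$ can be triangulated, so we assume $n\ge4$. After rescaling, each closed ball of radius $10$ lies in a set $U$ as above, with one constant $\Lambda$ for all of them.

\paragraph{Distance coordinates.}
Choose a finite set $P\subset M$ which comes within $1/(4\Lambda)$ of every point.

\begin{lemma}\label{l:net}
If $d(y,y')<1$, then some $p\in P$ satisfies $d(p,y)\le 2$ and $d(p,y)-d(p,y')\ge d(y,y')/2$.
\end{lemma}

\begin{proof}
We may assume that $t=d(y,y')$ is positive. We claim that $y'=\gamma(y,q,t)$ for some $q$ with $d(y,q)=1$. Let $O$ be the open unit ball about $y$. If the claim fails, there is a slightly smaller closed ball $O'\ni y'$ such that the contraction of $O$ to $y$ along $\gamma$ keeps $O- O'$ away from $y'$. This is impossible, since $H_n(O,O- O';\zz/2)\to H_n(M,M- y';\zz/2)$ is onto. Now take $p\in P$ within $1/(4\Lambda)$ of $q$. Then $3/4\le d(p,y)\le 5/4$, and \eqref{e:cone} gives
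\[
d(p,y')\le d(p,\gamma(y,p,t))+t/4=(1-t)\,d(p,y)+t/4\le d(p,y)-t/2.\qedhere
\]
\end{proof}

Let $\psi:\rr\to\rr$ be smooth and nondecreasing, equal to the identity on $(-\infty,2]$ and constant on $[3,\infty)$. By Lemma \ref{l:net}, the functions $\psi(d(p,\cdot))$, $p\in P$, give a bi-Lipschitz embedding of $M$ in some $\rr^m$. From now on we regard $M$ as a subset of $\rr^m$.

A \emph{chart} is a closed $d$-ball $B$ of radius $1/3$ about a point $o\in P$. The interiors of the charts cover $M$. Let $\Phi:B\to\rr^J$ have as its coordinates the functions $d(p,\cdot)$ with $p\in P$ and $d(p,o)\le4$. Then $\Phi$ is bi-Lipschitz, and there is a smooth map $G:\rr^J\to\rr^m$ with $G(\Phi(y))=y$ for $y\in B$. By \eqref{e:convex}, $B$ is preserved by $\gamma$ and
\[
\Phi(\gamma(x,y,t))\le(1-t)\Phi(x)+t\Phi(y)
\]
in each coordinate. So
\[
W:=\Phi(B)+[0,\infty)^J
\]
is a closed convex set. (The same convexity underlies the barycentric simplices of \cite{kl}.)

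Let $A$ be the simplex $\{a\in\rr^J: a_i\ge1,\ \sum a_i=3J\}$. For $y\in B$ let $A_y$ be the set of $a\in A$ such that $z\mapsto a\cdot z$ attains its minimum over $W$ at $\Phi(y)$. The set of pairs $(y,a)$ with $a\in A_y$ is compact. Moreover, $A_y$ is nonempty. Indeed, Lemma \ref{l:net} shows that
\[
\max_{a\in A}a\cdot z=\sum z_i+2J\max z_i\ge0
\]
for $z=\Phi(y')-\Phi(y)$, and hence for all $z\in W-\Phi(y)$; now apply the minimax theorem.

Given $z\in W$, choose $q\in B$ with $\Phi(q)\le z$. For $y\in B$ and $a\in A_y$, the vector $e=\Phi(y)+t(z-\Phi(y))-\Phi(\gamma(y,q,t))$ has nonnegative coordinates, so $|e|\le a\cdot e$. Since $a\cdot\Phi(\gamma(y,q,t))\ge a\cdot\Phi(y)$, we obtain
\begin{equation}\label{e:flow}
\bigl|\Phi(\gamma(y,q,t))-\Phi(y)-t(z-\Phi(y))\bigr|\le t\,a\cdot(z-\Phi(y)).
\end{equation}

\paragraph{Tangent vectors.}
Let $X$ be a subset of a Euclidean space. A vector $v$ is a \emph{$\delta$-direction} at $x\in X$ if there is a continuous map $\varphi$ from a neighborhood of $(x,0)$ in $X\times\rr$ to $X$ with
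\[
|\varphi(y,t)-y-tv|\le\delta|t|.
\]
It is \emph{tangent} at $x$ if it is a $\delta$-direction for every $\delta>0$. If $y$ is interior to a chart and $w$ is a $\delta$-direction of $\Phi(B)$ at $\Phi(y)$, then $dG(w)$ is a $\delta'$-direction of $M$ at $y$ for any $\delta'>\delta\|dG\|$.

For $x$ interior to a chart, let $T_x$ be the closure of the cone generated by $W-\Phi(x)$, and let $\Gamma_x$ be the dual cone. Thus $\Gamma_x$ consists of the linear functions which attain their minimum over $W$ at $\Phi(x)$. Put $L_x=T_x\cap(-T_x)=\Gamma_x^\perp$.

\begin{lemma}\label{l:tangent}
\begin{enumeratea}
\item The differential of $G$ at $\Phi(x)$ is injective on $L_x$ and takes its elements to tangent vectors of $M$ at $x$.
\item Given $x\in M$ and $\delta>0$, the vector $(y-x)/|y-x|$ is a $\delta$-direction of $M$ at $y$ for all $y\neq x$ close enough to $x$.
\end{enumeratea}
\end{lemma}

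\begin{proof}
(a) Let $w\in L_x$ and $\delta>0$. Choose $z\in W$ and $s>0$ with $|z-\Phi(x)-sw|<s\delta$. The vector $w$ is orthogonal to $A_x$. So for $y$ near $x$ and $a\in A_y$ we have $|z-\Phi(y)-sw|<s\delta$ and $|a\cdot w|<\delta$. By \eqref{e:flow}, $\gamma(y,q,t/s)$ displaces $\Phi(y)$ by $tw$ with error at most $(3J+2)\delta t$, for small $t\ge0$. For $t\le0$ do the same with $-w$. Thus $w$ is tangent to $\Phi(B)$. Hence $dG(w)$ is tangent to $M$, and it is nonzero when $w\ne0$ because $G$ is bi-Lipschitz on $\Phi(B)$.

(b) Write $\Phi(y)-\Phi(x)=\rho w$ with $|w|=1$, and let $y\to x$. We have $a\cdot w\le0$ for $a\in A_y$ and $a\cdot w\ge0$ for $a\in A_x$. As $A_y$ accumulates only on $A_x$, it follows that $a\cdot w=o(1)$, uniformly for $a\in A_y$. The sets $(W-\Phi(x))/\rho$ increase as $\rho$ decreases, and their union is dense in $T_x$. By compactness of $\{w'\in T_x:|w'|=2\}$, there is $z\in W$ with $z=\Phi(x)+2\rho w+o(\rho)$. So for $y'$ close enough to $y$,
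\[
z-\Phi(y')=\rho(w+o(1)),\qquad \Phi(x)-\Phi(y')=\rho(-w+o(1)),
\]
and $a\cdot w=o(1)$ for $a\in A_{y'}$. Applying \eqref{e:flow} to the two points $z$ and $\Phi(x)$ of $W$, we see that $w$ is an $o(1)$-direction at $\Phi(y)$. Finally, $y-x=\rho(dG(w)+o(1))$ and $\rho/|y-x|$ is bounded.
\end{proof}

\paragraph{A Sard theorem.}
The next lemma is a form of the theorem of Ewald, Larman and Rogers \cite{elr}, as refined by Fu, Pokorn\'y and Rataj \cite{fpr}. We include a proof along their lines, using Macbeath regions.

\begin{lemma}\label{l:elr}
Let $Z\subset\rr^l$ be compact and $u:Z\to\rr$ continuous. For almost every $\xi\in\rr^l$ there are only countably many $x\in Z$ with the following property: for some $a\in\rr^l$, both $u(y)-a\cdot y$ and $u(y)-(a+\xi)\cdot y$ attain their minimum over $Z$ at $x$.
\end{lemma}

\begin{proof}
Assume $Z\neq\emptyset$. Let $\bar u$ be the supremum of the affine functions lying below $u$, and let $h$ be the Legendre transform of $\bar u(y)+|y|^2/2$. Then $h$ is convex, its gradient is $1$-Lipschitz, and $\nabla h(x+a)=x$ whenever $a$ is a subgradient of $\bar u$ at $x$. So, for $x$ as in the lemma, $\nabla h$ equals $x$ along a segment $[z-\xi/2,z+\xi/2]$. Fix $R\ge1$. It suffices to show that for almost every $\xi$ with $|\xi|\le R$, only finitely many $x$ arise in this way with $|z|\le R$. Below, $C$ denotes constants depending only on $l$ and $R$.

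Let $E=\{(z,s):|z|\le2R,\ s\ge h(z)\}$. For $p\in E$ put $D_p=\{v:p\pm v\in E\}$. If $q=p+w$ with $2w\in D_p$, then $\frac12D_p\subset D_q\subset\frac32D_p$, because
\[
q\pm\tfrac12v=\tfrac12(p+2w)+\tfrac12(p\pm v),\qquad p\pm\tfrac23v=\tfrac13(p-2w)+\tfrac23(q\pm v).
\]
Consequently, $D_p\subset3D_{p'}$ whenever $p+\frac12D_p$ meets $p'+\frac12D_{p'}$.

Fix $0<\rho<1$ and consider the points $p=(z,h(z)+\rho^2)$ with $|z|\le R$. Convexity and the Lipschitz bound on $\nabla h$ give the following.
\begin{enumerate}[\upshape (i)]
\item $D_p$ contains $(0,\rho^2)$, and it contains $(w,\nabla h(z)\cdot w)$ for $|w|\le\rho$.
\item Every $(w,s)\in D_p$ satisfies $|s-\nabla h(z)\cdot w|\le\rho^2$.
\item $p+D_p$ lies between the graphs of $h$ and $h+2\rho^2$.
\end{enumerate}
Choose a maximal family of such points $p_j$, over points $z_j$, for which the sets $p_j+\frac12D_{p_j}$ are disjoint. By (i) and (iii), it is finite and $\sum\vol D_{p_j}\le C\rho^2$. Let $D_j$ be the projection of $D_{p_j}$ to $\rr^l$. The convex set $D_{p_j}$ contains a vertical segment of length $2\rho^2$, so $\sum\vol D_j\le C$. Thus the function $\nu_\rho(\xi)=\#\{j:\xi\in6D_j\}$ has integral at most $C$.

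Suppose $\nabla h=x$ on $[z-\xi/2,z+\xi/2]$, and let $p$ be the point over $z$. Then $\frac12(\xi,x\cdot\xi)\in D_p$, and $D_p\subset3D_{p_j}$ for some $j$. Hence $\xi\in6D_j$, and (i) and (ii) give $|x-\nabla h(z_j)|\le3\rho$. So the number of such $x$ is at most $\liminf_{i}\nu_{1/i}(\xi)$. By Fatou's Lemma this is finite almost everywhere.
\end{proof}

\begin{lemma}\label{l:sard}
Let $g:\rr^m\to\rr^k$ and $f:\rr^m\to\rr$ be smooth. For almost every linear function $\xi$, at all but countably many points of $M\cap g^{-1}(0)$ there is a tangent vector $v$ with $dg(v)=0$ and $d(f+\xi)(v)\ne0$.
\end{lemma}

\begin{proof}
It is enough to consider points interior to one chart $B$. By scaling and Fubini's Theorem, it is also enough to prove the assertion for $\xi+\xi_0f$, for almost every $\hat\xi=(\xi,\xi_0)\in\rr^{m+1}$. Put $\hat G=(G,f\circ G)$ and $Z=B\cap g^{-1}(0)$. For $b\in\mathbb Q^J$ put $u_b(z)=|z|^2+b\cdot z$.

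Suppose there is no such $v$ at $x\in Z$. All gradients below are taken at $\Phi(x)$. By Lemma \ref{l:tangent}(a), there is $c\in\rr^k$ such that the gradient of
\[
\zeta=\hat\xi\cdot\hat G+c\cdot(g\circ G)
\]
is orthogonal to $L_x$, that is, it lies in the span of $\Gamma_x$. Since $d\hat G$ is injective on $L_x$, the cone $\Gamma_x$ and the gradients $\nabla(a\cdot\hat G)$, $a\in\rr^{m+1}$, together span $\rr^J$. So the vectors $\omega+\nabla(a\cdot\hat G)-2\Phi(x)$, with $\omega$ in the relative interior of $\Gamma_x$ and $a$ small, fill an open set. Let $b$ be a rational one. Then $u_b-a\cdot\hat G$ has gradient $\omega$, and its Hessian is positive definite on a closed ball containing $\Phi(B)$. For a large integer $j$ the function $u_b-a\cdot\hat G-\zeta/j$ is still convex there, and its gradient is still in $\Gamma_x$. Hence both functions attain their minimum over $\Phi(B)$ at $\Phi(x)$.

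On $\Phi(Z)$ we have $\zeta=\hat\xi\cdot\hat G$. So, if we embed $Z$ in $\rr^{m+1}$ by $\hat G\circ\Phi$, then $x$ has the property in Lemma \ref{l:elr} for the function $u_b\circ\Phi$ and the vector $\hat\xi/j$. There are only countably many pairs $(b,j)$, and the lemma follows.
\end{proof}

\paragraph{Regular maps.}
A smooth map $g:\rr^m\to\rr^k$ is \emph{regular} at $x\in M$ if there are a constant $C$ and a continuous map $\lambda$ from a neighborhood of $(x,0)$ in $M\times\rr^k$ to $M$ with
\begin{equation}\label{e:regular}
g(\lambda(y,b))=g(y)+b,\qquad|\lambda(y,b)-y|\le C|b|.
\end{equation}

\begin{lemma}\label{l:regular}
Suppose that $g$ is regular at $x$.
\begin{enumeratea}
\item If $y$ is near $x$ and the differential of $g'$ at $y$ is near that of $g$ at $x$, then $g'$ is regular at $y$. In particular, regularity depends only on the differential. The differential is onto, so $k\le m$. The composite of $g$ with a linear surjection is regular at $x$.
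\item If $v$ is tangent at $x$, $dg(v)=0$ and $df(v)\ne0$, then $(g,f)$ is regular at $x$.
\item If $f(y)=|y-x|^2$, then $(g,f)$ is regular at all $y\ne x$ near $x$ with $g(y)=g(x)$.
\end{enumeratea}
\end{lemma}

\begin{proof}
Suppose $\lambda_0$ satisfies the inequality in \eqref{e:regular}, and satisfies the equation up to an error of at most $|b|/2$. Put $y_0=y$ and $y_{j+1}=\lambda_0(y_j,g(y)+b-g(y_j))$. The error is at least halved at each step, so near $(x,0)$ the $y_j$ converge uniformly to an exact solution. The map $\lambda$ for $g$ is such an approximate solution for $g'$ near $y$. This proves the first assertion of (a), and the others follow from the definition.

Let $y$ be near $x$ and let $v$ be a $\delta$-direction at $y$, with map $\varphi$. Put
\[
\varphi'(z,t)=\lambda\bigl(\varphi(z,t),\,g(z)-g(\varphi(z,t))\bigr).
\]
This motion preserves $g$. Near $(y,0)$ it satisfies $|\varphi'(z,t)-z-tv|\le\delta'|t|$ for any given $\delta'>\delta+C|dg(v)|+C\delta\|dg\|$, the differentials being taken at $y$. Suppose that
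\begin{equation}\label{e:test}
2\delta'\|df\|<|df(v)|.
\end{equation}
Then $\varphi'(\cdot,s/df(v))$ changes $f$ by $s$, with error at most $|s|/2$. By iteration we can change $f$ by exactly $s$ while keeping $g$ fixed and moving a distance $O(|s|)$. Adjusting first $g$ and then $f$, we see that $(g,f)$ is regular at $y$. In (b), condition \eqref{e:test} holds with $y=x$ and $\delta$ small. In (c), take $v=(y-x)/|y-x|$. Then $|df(v)|=\|df\|$, and $dg(v)\to0$ as $y\to x$ because $g(y)=g(x)$. So \eqref{e:test} follows from Lemma \ref{l:tangent}(b).
\end{proof}

\paragraph{Pieces.}
A \emph{region} of codimension $k$ is a set
\[
Y=\{x\in M: g_1(x)=\dots=g_k(x)=0,\ g_{k+1}(x)\ge0,\dots,g_r(x)\ge0\},
\]
together with its list of smooth functions $g_i$. The functions which vanish at $x\in Y$ are \emph{active} there; they form a map $g^x$. Let $\partial Y$ be the set where some $g_i$ with $i>k$ is active, and let $Y^\circ=Y-\partial Y$. We call $Y$ a \emph{piece} if $g^x$ is regular at $x$ for all $x\in Y$. A smooth map $F:\rr^m\to\rr^l$ is \emph{regular on $Y$} at $x$ if $(g^x,F)$ is regular at $x$. By Lemma \ref{l:regular}(a), this is an open condition on $x\in Y$ and on $F$. A point $b$ is a \emph{regular value} of $F$ on $Y$ if the condition holds along $Y\cap F^{-1}(b)$. Regular values form an open set, and their fibers are pieces of codimension $k+l$. None of these notions changes if we multiply a $g_i$ by a function positive on $Y$, or discard an inequality which is nowhere active.

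Applying Lemma \ref{l:sard} to each sublist of the $g_i$, and using Lemma \ref{l:regular}(b), we get two general position statements. Each can be applied to finitely many regions at once.
\begin{enumerate}[\upshape (G1)]
\item If $Y$ is a piece, then for almost every linear function $\xi$ there is a countable set $E$ such that each $x\in Y- E$ has a tangent vector $v$ with $dg^x(v)=0$ and $\xi(v)>0$. In particular, $\xi$ is regular on $Y$ outside $E$.
\item If $g^x$ is regular at all but countably many points $x$ of a region $Y$, then any smooth function has $0$ as a regular value on $Y$ after adding a suitable, arbitrarily small, affine function.
\end{enumerate}
In (G2) the constant term is chosen so that the zero set misses the countably many exceptional points.

\begin{lemma}\label{l:lift}
Let $b_0$ be a regular value of $F$ on a region $Y$. There are an open ball $V$ about $b_0$ and a continuous map $\Theta:(Y\cap F^{-1}(V))\times V\to Y$ such that $F(\Theta(y,b))=b$, $\Theta(y,F(y))=y$, and the same functions are active at $\Theta(y,b)$ as at $y$. Hence, over $V$, the pair $(Y,\partial Y)$ is fiber homotopy equivalent to $(Y_0,\partial Y_0)\times V$, where $Y_0$ is the fiber over $b_0$.
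\end{lemma}

\begin{proof}
Cover $Y_0$ by finitely many neighborhoods $U_i$ of points $x_i\in Y_0$ such that a map $\lambda_i$ for $(g^{x_i},F)$ is defined over $U_i$, and the remaining functions are positive on $U_i$. Choose functions $\rho_i\ge0$, with compact support in $U_i$, whose sum is $1$ near $Y_0$. Starting from $y$, apply in turn the maps $\lambda_i(\cdot,(0,\rho_i(y)(b-F(y))))$, omitting those with $\rho_i(y)=0$. For small $V$ this defines $\Theta$. The map $y\mapsto(\Theta(y,b_0),F(y))$ has fiber homotopy inverse $\Theta$; the homotopies are obtained by moving out and back over part of a straight segment in $V$.
\end{proof}

\begin{lemma}\label{l:piece}
Let $Q$ be a piece of codimension $k$.
\begin{enumeratea}
\item $Q$ and $\partial Q$ are Euclidean neighborhood retracts, and $Q^\circ$ is dense in $Q$.
\item Adding small affine functions to the $g_i$ gives a piece $Q'$ with $(Q',\partial Q')\simeq(Q,\partial Q)$.
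\item If $Q$ is contractible, then $k\le n$ and $\partial Q$ has the homology of $S^{n-k-1}$. (For $k=n$ this means that $\partial Q$ is empty.)
\item If $x\in Q$ and $r$ is small, then $(0,r^2]$ consists of regular values of $|y-x|^2$ on $Q$, and $\{y\in Q:|y-x|\le r\}$ is contractible.
\end{enumeratea}
\end{lemma}

\begin{proof}
(a) Near $x$, the set $Q$ is the preimage under $g^x$ of a face of an orthant. If $\pi$ is a retraction onto that face, then $\lambda(y,\pi(g^x(y))-g^x(y))$ is a local retraction of $M$ onto $Q$. The same argument applies to $\partial Q$. Density follows from \eqref{e:regular}.

(b) Let $s\in\rr^p$ parametrize the affine perturbations. The perturbed sets form a region in $M\times\rr^p$. Lemmas \ref{l:regular}(a) and \ref{l:lift} apply there with the same proofs. At $(x,0)$, the differentials of $s$ and of the active functions span the same space as $ds$ and $dg^x$. So $0$ is a regular value of the proper map $s$, and Lemma \ref{l:lift} gives the result.

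(c) Replace each equation $g_i=0$ by $-\delta\le g_i\le\delta$. For small $\delta$ this gives a piece $\hat Q$ of codimension $0$, with $(\hat Q,\partial\hat Q)\simeq(Q,\partial Q)\times(I^k,\partial I^k)$ by Lemma \ref{l:lift}. Patching the maps $\lambda$ as in that lemma, but now increasing all the active functions, we push $\hat Q$ instantly into $\hat Q^\circ$. So $\hat Q^\circ$ is a contractible open subset of $M$. By Poincar\'e duality, $H^*(\hat Q,\partial\hat Q)=H_c^*(\hat Q^\circ)$ is $\zz$ in degree $n$ and zero otherwise. The assertion follows.

(d) The first claim is Lemma \ref{l:regular}(c), applied to the sublists of $g^x$. By Lemma \ref{l:lift}, the ball in $Q$ deformation retracts onto any smaller concentric ball. Since $Q$ is locally contractible, the ball is contractible.
\end{proof}

\paragraph{Cutting into contractible pieces.}
If $0$ is a regular value of $f$ on a piece $Q$, then $f$ \emph{cuts} $Q$ into the pieces $Q\cap\{f\ge0\}$ and $Q\cap\{f\le0\}$. Fix $\eps>0$. Call $Q$ \emph{divisible} if by cutting it, then cutting the resulting pieces, and so on finitely many times, we can reach pieces each of which is either empty, or contractible and of diameter $<\eps$.

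\begin{prop}\label{p:divide}
Every piece is divisible. The piece $M$ can be divided so that each resulting nonempty piece $\gs$ has $\partial\gs$ simply connected.
\end{prop}

\begin{proof}
Pieces of codimension $>m$ are empty. We fix $k$, assume that all pieces of codimension $>k$ are divisible, and consider a piece $Q$ of codimension $k$.

\smallskip\noindent
\emph{Step 1: products.} Let $Y$ be a region of codimension $k$ and let $b$ be a regular value on $Y$ of $F:\rr^m\to\rr^l$, where $l=1$ or $2$. Then $b$ has a neighborhood $V$ of regular values such that $Y\cap F^{-1}(D)$ is divisible whenever $D\subset V$ is an interval ($l=1$) or a disk with corners, defined by transverse smooth inequalities ($l=2$).

Indeed, the fiber over $b$ is divisible by induction. By openness of regularity, the functions used to cut the fiber also cut $Y\cap F^{-1}(D)$ when $V$ is small. Emptiness and the bound on diameters persist by compactness. By Lemma \ref{l:lift}, each resulting piece $\gs$ satisfies
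\begin{equation}\label{e:product}
(\gs,\partial\gs)\simeq(\tau,\partial\tau)\times(D,\partial D),
\end{equation}
where $\tau$ is the corresponding piece of the fiber.

It follows that if $[a,b]$ consists of regular values of a function $w$ on $Y$, then $Y\cap\{a\le w\le b\}$ is divisible: first cut it at closely spaced levels of $w$. We call such a piece a \emph{band} for $w$.

\smallskip\noindent
\emph{Step 2: balls.} Choose $\xi$ and $E$ for $Q$ as in (G1). The points where $\xi$ is not regular on $Q$ form a compact subset of $E$. Enumerate them. About each one that has not yet been covered, choose a closed Euclidean ball of diameter $<\eps$, as in Lemma \ref{l:piece}(d), which misses the earlier balls and whose boundary misses $E$. By compactness only finitely many balls are chosen. Cut them out of $Q$. It remains to divide the piece
\[
Q_1=Q\cap\{u\ge0\},
\]
where $u$ is the product of the functions $|y-x_i|^2-r_i^2$ defining the balls. Put $S=Q\cap\{u=0\}$. The function $\xi$ is regular on $Q$ at each point of $Q_1$, but it can fail to be regular on $Q_1$ at points of $S$.

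Let $U_+$, respectively $U_-$, be the set of points of $Q$ at which $s\xi+(1-s)u$, respectively $-s\xi+(1-s)u$, is regular on $Q$ for all $s\in[0,1]$. These sets are open, and they cover $S$. To see this, let $x\in S$ and take $v$ as in (G1). If $du(v)\ne0$, Lemma \ref{l:regular}(b) puts $x$ in $U_+$ or $U_-$ according to the sign of $du(v)$. If $du(v)=0$, the same lemma shows that $(g^x,u,\xi)$ is regular, and then $x$ lies in both sets.

By compactness, these properties survive a small change of $\xi$. So, applying (G1) to $Q_1$, we may also assume that $\xi$ is regular on $Q_1$ outside a countable set. In particular, its regular values on $Q_1$ are dense.

\smallskip\noindent
\emph{Step 3: thin slabs.} It now suffices to find, about each $t\in\rr$, an open interval $I_t$ such that the slab $Q_1\cap\{t_0\le\xi\le t_1\}$ is divisible for any regular values $t_0<t_1$ of $\xi$ on $Q_1$ in $I_t$.

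Choose a smooth function $h$ which is negative on $S- U_+$ and positive on $S- U_-$. By (G2), we may assume that $0$ is a regular value of $h$ on the region $Q_1\cap\{\xi=t\}$. If $I_t$ is short, then $(\xi,h)$ is regular on $Q_1$ wherever $\xi\in I_t$ and $h=0$. So $h$ cuts the slab in two. We treat the half where $h\ge0$; for the other half, replace $\xi$ by $-\xi$.

Put $Y=Q\cap\{h\ge0\}$, $\alpha=\xi-t_0$, $\ell=t_1-t_0$ and $F=(\alpha,u)$. Our half slab is the preimage in $Y$ of the half strip $[0,\ell]\times[0,\infty)$. There is $u_0>0$ such that, for all sufficiently short $I_t$, we have $2\ell<u_0$ and the following hold.
\begin{enumerate}[\upshape (i)]
\item $\alpha$ is regular on $Y$ throughout the half slab.
\item Every convex combination of $\alpha$ and $u$ is regular on $Y$ at the points of the half slab where $u\le u_0$.
\item The corners $(0,0)$ and $(\ell,0)$ are regular values of $F$ on $Y$.
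\end{enumerate}
By compactness, (i) need only be checked where $\xi=t$, and (ii) where $\xi=t$ and $u=0$. There they follow from Step 2 if $h>0$, and from the choice of $h$ if $h=0$. Likewise, (iii) follows from the choice of $t_0,t_1$ if $h>0$, and from the choice of $h$ if $h=0$.

\smallskip\noindent
\emph{Step 4: cutting the half strip.} Choose $0<\eta<\ell/10$ so that the squares $[0,3\eta]^2$ and $[\ell-3\eta,\ell]\times[0,3\eta]$ lie in the neighborhoods of the corners provided by Step 1. Let $\kappa$ be a smooth even convex function with $\kappa(s)=|s|$ for $|s|\ge\eta$, and put
\[
\chi=\tfrac12\bigl(\alpha+u-\kappa(\alpha-u)\bigr)-\eta,\qquad\omega=\chi+\ell-\alpha.
\]
Thus $\chi$ is a smoothing of $\min(\alpha,u)-\eta$. Its differential is a convex combination of $d\alpha$ and $du$, and equals $d\alpha$ where $u\ge\alpha+\eta$. The curve $\chi=0$ runs down the line $\alpha=\eta$, turns inside the first square, and continues along the line $u=\eta$.

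Cut the half strip along $\chi=0$. Cut the part $\chi\le0$ along $u=3\eta$, and its lower part along $\alpha=3\eta$. Cut the part $\chi\ge0$ along $\omega=\eta$, which is the segment from $(\ell-\eta,\eta)$ to $(\ell,2\eta)$. These induce cuts of the half slab: for the first this follows from (i)--(iii), and the other three take place in the two squares. We get five parts. Two are disks with corners contained in the squares, so their preimages in $Y$ are divisible by Step 1. The others are
\begin{gather*}
R_1=[0,\eta]\times[3\eta,\infty),\qquad R_2=[3\eta,\ell]\times[0,\eta],\\
R_3=\{\chi\ge0,\ \alpha\le\ell,\ \omega\ge\eta\}.
\end{gather*}
The preimage of $R_1$ is a band for $\alpha$, by (i) and because its side $u=3\eta$ consists of regular values of $F$. Similarly, the preimage of $R_2$ is a band for $u$, by (ii). Finally, put $w=\chi/\omega$ where $\omega\ge\eta$, and extend it smoothly. Then $R_3=\{\omega\ge\eta,\ 0\le w\le1\}$ and
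\[
\omega\,dw=(1-w)\,d\chi+w\,d\alpha.
\]
On $R_3$ this is a convex combination of $d\alpha$ and $du$, and it equals $d\alpha$ where $u\ge u_0$. The side $\omega=\eta$ consists of regular values of $F$, and along it $dw$ is independent of $d\omega=du-d\alpha$. By (i) and (ii), the preimage of $R_3$ is a band for $w$. So all five parts are divisible, and the induction is complete.

\smallskip
When $Q=M$, each nonempty final piece $\gs$ is either a ball from Step 2 or a product as in \eqref{e:product}. For a ball with center $x$, Lemmas \ref{l:lift} and \ref{l:piece}(d) show that $\partial\gs$, and every smaller punctured ball, includes into $\gs- x$ by a homotopy equivalence. For a small enough punctured ball this inclusion factors through a copy of $\rr^n- 0$. So $\partial\gs$ is simply connected. For a product, $\partial\gs$ is homotopy equivalent to the join $\partial\tau*S^{l-1}$. This is simply connected, since $\partial\tau$ is connected by Lemma \ref{l:piece}(c).
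\end{proof}

\paragraph{The triangulation.}
We need two recognition theorems. A simplicial complex is a \emph{polyhedral homology $n$-manifold} if the link of each $j$-simplex has the homology of $S^{n-j-1}$. For $n\ge4$, such a complex is a topological manifold if the links of its vertices are simply connected. This is due to Edwards and Cannon \cite{ed,can} for $n\ge5$, and follows from the Poincar\'e Conjecture \cite{mt} for $n=4$.

A map $f:M'\to M$ is an \emph{$\eps$-equivalence} if there is a map $f':M\to M'$ with homotopies $ff'\simeq\mathrm{id}$ and $f'f\simeq\mathrm{id}$, such that the tracks of the first, and the images under $f$ of the tracks of the second, have diameter $<\eps$. For each closed metric $n$-manifold $M$ there is $\eps>0$ such that any closed $n$-manifold with an $\eps$-equivalence to $M$ is homeomorphic to $M$. This is due to Chapman and Ferry \cite{cf} for $n\ge5$ and to Ferry and Weinberger \cite[Theorem 4]{fw} for $n=4$; see also \cite[\S4]{ln2}.

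\begin{proof}[Proof of the Main Theorem]
Berestovskii's theorem shows that (a) implies (b), and we noted above that (b) implies (c). Assume (c), and take $\eps$ as in the preceding paragraph for $M\subset\rr^m$.

Say that a finite family of smooth functions is \emph{transverse} if, at each $x\in M$, the members vanishing at $x$ form a regular map. A \emph{face} of codimension $k$ is a piece obtained by setting $k$ of the members equal to zero and imposing one of the conditions $\ge0$, $\le0$ on each of the others. We construct transverse families $\mathcal G_0\subset\mathcal G_1\subset\cdots$ and closed sets $M=X_0\supset X_1\supset\cdots$, where $X_k$ is a union of faces of $\mathcal G_k$ of codimension $k$.

Start with $\mathcal G_0=\emptyset$. Given $\mathcal G_k$ and $X_k$, use Proposition \ref{p:divide} to divide every face of codimension $k$ contained in $X_k$. Adjoin one function to $\mathcal G_k$ for each cut. By (G2), we can perturb the new functions one at a time so that the enlarged family $\mathcal G_{k+1}$ is transverse. By Lemma \ref{l:piece}(b) and compactness, the perturbed cuts still have all the properties in Proposition \ref{p:divide}. Call the resulting nonempty pieces the \emph{cells} of codimension $k$, and let $X_{k+1}$ be the union of their boundaries. By Lemma \ref{l:piece}(c), $X_{n+1}$ is empty.

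If $\gs\neq\tau$ are cells of codimension $k$, then $\gs^\circ$ misses $\tau$, since they lie in different faces or on opposite sides of a cut. Also $\partial\gs$ is a union of faces of $\mathcal G_{k+1}$ of codimension $k+1$, and hence is a union of cells. So the sets $\gs^\circ$ partition $M$, and each cell is a union of some of them. Order the cells by inclusion, and let $K$ be the simplicial complex of chains of cells. Write $K_{\le\gs}$, $K_{<\gs}$ and $K_{>\gs}$ for the evident subcomplexes.

The cell $\gs$ and the cone $K_{\le\gs}$ are both absolute retracts. Working up the poset, we therefore obtain maps $K\to M$ and $M\to K$, taking $K_{\le\gs}$ into $\gs$ and $\gs$ into $K_{\le\gs}$. In the same way we obtain homotopies from their composites to the identity which preserve these sets. Thus $K\to M$ is an $\eps$-equivalence, and $K_{<\gs}\simeq\partial\gs$. It remains to show that $K$ is an $n$-manifold.

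Let $\gs$ be a cell of codimension $k$, with equations $g=(g_1,\dots,g_k)$. By transversality, there is a point $y\in\gs^\circ$ where no other member of $\mathcal G_{n+1}$ vanishes, and $g$ takes neighborhoods of $y$ to neighborhoods of $0$. For each cell $\tau\ge\gs$, the set $\tau^\circ$ agrees near $y$ with $g^{-1}(C_\tau)$, where $C_\tau\subset\rr^k$ is a product of factors $\{0\}$, $(0,\infty)$, $(-\infty,0)$ or $\rr$, of the same codimension as $\tau$. These cones partition $\rr^k$, we have $C_\gs=\{0\}$, and the closure of $C_\tau$ is the union of the $C_{\tau'}$ with $\gs\le\tau'\le\tau$. For $\tau>\gs$ the cone $C_\tau$ misses $0$, so it has a half-line factor, and its closure meets the unit sphere in a ball. Hence the cells $\tau>\gs$ form the face poset of a regular CW structure on $S^{k-1}$. It follows that $K_{>\gs}$ is a $(k-1)$-sphere. It also follows that, if $\tau>\gs$ has codimension $k'$, then the cells strictly between $\gs$ and $\tau$ span a $(k-k'-2)$-sphere.

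The link in $K$ of a chain $\gs_0<\dots<\gs_j$ is the join of $K_{<\gs_0}$ with $j+1$ of these spheres. By Lemma \ref{l:piece}(c), it has the homology of $S^{n-j-1}$. The link of the vertex $\gs$ is homotopy equivalent to $\partial\gs*S^{k-1}$. For $k=0$ this is simply connected by Proposition \ref{p:divide}. For $k>0$ it is simply connected because $\partial\gs$ has the homology of $S^{n-k-1}$ and $n\ge4$. So $K$ is a closed $n$-manifold, and by the choice of $\eps$ it is homeomorphic to $M$.
\end{proof}

\begin{proof}[Proof of the Corollary]
By the Main Theorem and \cite{gs5,man}, a closed weakly convex manifold of dimension $\ge5$ has $\sq(\gD)=0$. Under a homotopy equivalence of closed manifolds, $\gD$ changes by a class pulled back from $H^4(G/\mathrm{TOP};\zz/2)$. This group is spanned by the square of a class of degree $2$ and the reduction of an integral class \cite{mm}, so $\sq$ vanishes on it. Thus $\sq(\gD)$ is a homotopy invariant, which gives (a). In (b), we have $f^*\beta(\gD(M))=\beta(\gD(M'))=0$, so $\beta(\gD(M))=0$. For (c), note that the characteristic number $\sq(\gD)[M^5]$ is a cobordism invariant.
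\end{proof}

\begin{remarks}
(a) We have not decided whether every closed aspherical $5$-manifold can be triangulated. The Main Theorem shows that a counterexample cannot be proved aspherical by giving it a metric of nonpositive curvature, in the sense of either Alexandrov or Busemann.

(b) For $n\ge5$, ``triangulated'' cannot be improved to ``PL,'' even for locally $\cat(0)$ manifolds, because of the examples in \cite{dj}.

(c) The triangulation is not claimed to be compatible with the metric. In particular, we do not know whether a closed locally $\cat(0)$ manifold always has a piecewise Euclidean locally $\cat(0)$ metric.
\end{remarks}

\end{document}
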